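\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\BM}{\mathcal{BM}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\supp}{\operatorname{supp}}
\allowdisplaybreaks

\begin{document}

\title[Bi-parameter flag multipliers by partial summation]
{H\"older type estimates for bi-parameter trilinear flag multipliers
by partial summation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof that the trilinear Fourier multiplier with flag symbol
$m_1(\xi,\eta,\zeta)m_2(\eta,\zeta)$, where $m_1,m_2$ are bi-parameter
symbols, maps $L^{p_1}\times L^{p_2}\times L^{p_3}$ into $L^r$ for
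$1<p_1,p_2,p_3<\infty$ and $1/r=1/p_1+1/p_2+1/p_3$. Lu, Pipher and Zhang
obtained this estimate under the conjectural hypothesis that it holds for the
symbols $m'(\xi_1,\eta_1,\zeta_1)m''(\eta_2,\zeta_2)$. We need no such
hypothesis, and we use no multilinear theorem. The proof consists of a
summation by parts and two applications of one linear maximal inequality. It
also gives weighted estimates, and the estimates for the corresponding
pseudo-differential operators.
\end{abstract}
\maketitle

\section{Introduction}

Let $\mathcal M(\R^n)$ be the class of symbols which are smooth off the origin
and satisfy $|\partial^\alpha m(u)|\lesssim|u|^{-|\alpha|}$. According to the
Coifman--Meyer theorem \cite{CM,GT,KS}, the $n$-linear multiplier with such a
symbol obeys the same $L^p$ estimates as the product of $n$ functions, as long
as the inputs have exponents greater than $1$ and the output has a finite
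exponent.

In the bi-parameter setting the $n$ frequencies lie in $\R^2$. Let $u\in\R^n$
collect their first coordinates and $v\in\R^n$ their second coordinates. We
write $m\in\BM(\R^{2n})$ if $m$ is smooth where $u\ne0$ and $v\neq0$, and
\begin{equation}\label{BM}
|\partial_u^\alpha\partial_v^\beta m|\lesssim|u|^{-|\alpha|}|v|^{-|\beta|}
\qquad\text{for all }\alpha,\beta .
\end{equation}
Muscalu, Pipher, Tao and Thiele \cite{MPTT1,MPTT2} extended the Coifman--Meyer
theorem to this class.

A different extension concerns symbols with a flag singularity. For Schwartz
functions $f,g,h$, put
\begin{equation}\label{op}
T_{m_1,m_2}(f,g,h)(x):=\int m_1(\xi,\eta,\zeta)m_2(\eta,\zeta)
\hat f(\xi)\hat g(\eta)\hat h(\zeta)e^{2\pi ix\cdot(\xi+\eta+\zeta)}
\,d\xi\,d\eta\,d\zeta .
\end{equation}
We are interested in the exponents
\begin{equation}\label{exp}
1<p_1,p_2,p_3<\infty,\qquad \frac1r=\frac1{p_1}+\frac1{p_2}+\frac1{p_3}.
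\end{equation}

\begin{theorem}[\cite{Mu}]
If $m_1\in\mathcal M(\R^3)$ and $m_2\in\mathcal M(\R^2)$, then $T_{m_1,m_2}$
maps $L^{p_1}(\R)\times L^{p_2}(\R)\times L^{p_3}(\R)$ into $L^r(\R)$ for the
exponents \eqref{exp}.
\end{theorem}

Miyachi and Tomita \cite{MT} extended this theorem to Hardy spaces. Muscalu
asked whether it has a bi-parameter analogue, a question recorded as open in
\cite{MZ,BZ}. Muscalu and Zhai \cite{MZ} settled the case in which $g$ and $h$
are tensor products. For general functions, Lu, Pipher and Zhang gave the
following conditional result, and conjectured that its hypothesis is true.

\begin{theorem}[{\cite[Theorem 1.7]{LPZ}}]\label{LPZthm}
Suppose that the trilinear multipliers on $\R^2$ with symbols
$m'(\xi_1,\eta_1,\zeta_1)m''(\eta_2,\zeta_2)$, where $m'\in\mathcal M(\R^3)$
and $m''\in\mathcal M(\R^2)$, map $L^{p_1}\times L^{p_2}\times L^{p_3}$ into
$L^r$ for the exponents \eqref{exp}. Then so does $T_{m_1,m_2}$, for all
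$m_1\in\BM(\R^6)$ and $m_2\in\BM(\R^4)$.
\end{theorem}

The purpose of this paper is to prove the conclusion directly. Below, $A_p$ is
the Muckenhoupt class associated with axis-parallel rectangles in $\R^2$. Our
main result is the following.

\begin{theorem}\label{main}
Let $m_1\in\BM(\R^6)$ and $m_2\in\BM(\R^4)$, and assume \eqref{exp}. Then
\[
\|T_{m_1,m_2}(f,g,h)\|_{L^r}\lesssim
\|f\|_{L^{p_1}}\|g\|_{L^{p_2}}\|h\|_{L^{p_3}},
\qquad f,g,h\in\mathcal S(\R^2).
\]
More generally, if $w_n\in A_{p_n}$ for $n=1,2,3$ and
$w=w_1^{r/p_1}w_2^{r/p_2}w_3^{r/p_3}$, then $T_{m_1,m_2}$ maps
$L^{p_1}(w_1)\times L^{p_2}(w_2)\times L^{p_3}(w_3)$ into $L^r(w)$. Only
finitely many of the bounds \eqref{BM} enter the constants.
\end{theorem}

This contains Theorem \ref{LPZthm}. It also proves the conjectured hypothesis,
which is the case $m_1=m'$, $m_2=m''$. We do not consider the endpoints
$p_n=\infty$. For tensor products, the same proof recovers the weighted mixed
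norm estimate of \cite[Theorem 1.9]{LPZ}.

\begin{theorem}\label{mixed}
Let $m_1,m_2$ be as above, $g=g_1\otimes g_2$ and $h=h_1\otimes h_2$. For
$i=1,2$, suppose that $(p_1,p_{2,i},p_{3,i},r)$ satisfies \eqref{exp} and that
$w_{1,i}\in A_{p_1}(\R)$, $w_{2,i}\in A_{p_{2,i}}(\R)$,
$w_{3,i}\in A_{p_{3,i}}(\R)$. If
$w(x)=\prod_i\big(w_{1,i}^{r/p_1}w_{2,i}^{r/p_{2,i}}w_{3,i}^{r/p_{3,i}}\big)(x_i)$,
then
\[
\|T_{m_1,m_2}(f,g,h)\|_{L^r(w)}\lesssim
\|f\|_{L^{p_1}(w_{1,1}\otimes w_{1,2})}
\prod_{i=1}^2\|g_i\|_{L^{p_{2,i}}(w_{2,i})}\|h_i\|_{L^{p_{3,i}}(w_{3,i})}.
\]
\end{theorem}

Next, let $a(x,\xi,\eta,\zeta)$ and $b(x,\eta,\zeta)$ be smooth symbols in the
bi-parameter class $BS^0_{1,0}$. In the notation of \eqref{BM}, this means that
\begin{equation}\label{BS}
|\partial_x^\gamma\partial_u^\alpha\partial_v^\beta a|\lesssim
(1+|u|)^{-|\alpha|}(1+|v|)^{-|\beta|}\qquad\text{for all }\alpha,\beta,\gamma,
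\end{equation}
and likewise for $b$. Define $T_{a,b}$ by \eqref{op}, with $a,b$ in place of
$m_1,m_2$. The one-parameter operator was treated in \cite{LZ}. The next
statement is \cite[Theorem 1.10]{LPZ} with its hypothesis removed.

\begin{theorem}\label{pseudo}
For $a,b\in BS^0_{1,0}$ and the exponents \eqref{exp}, the operator $T_{a,b}$
maps $L^{p_1}\times L^{p_2}\times L^{p_3}$ into $L^r$.
\end{theorem}

The proof of Theorem \ref{main} starts by expanding the symbols in Fourier
series, which leads to sums of the form $\sum_jP_jf\sum_kc(j,k)G_k$. Here
$j\in\Z^2$ is the scale of $m_1$, $k\in\Z^2$ is the scale of $m_2$, and $G_k$
is a product of Littlewood--Paley pieces of $g$ and $h$. The coefficient
$c(j,k)$ has bounded variation in $k$. Summation by parts therefore bounds the
inner sum by the largest rectangular partial sum of the $G_k$. This step
replaces the double Taylor expansion of \cite{LPZ}, and it leaves no remainder
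terms. Both the outer sum and the largest partial sum are then controlled by
the linear Proposition \ref{max}, and H\"older's inequality finishes the proof.
All frequency configurations are covered by the same chain of inequalities, so
we need neither the theorem of \cite{MPTT1,MPTT2} nor discrete model operators.

Several ingredients come from earlier work. The Fourier expansion of symbols
is due to Coifman and Meyer, and hybrid square and maximal functions are used
in \cite{MPTT1}. Miyachi and Tomita \cite{MT} studied one-parameter flag
multipliers through Littlewood--Paley and Hardy space theory, and their work
also lies behind \cite{LPZ}. Lemma \ref{lem} is a form of the known comparison
between maximal and square functions in product Hardy spaces
\cite{GS,DHLW}; we include a proof, modelled on the level set argument of
\cite{CFS}. Benea and Muscalu \cite{BM} proved vector-valued reverse square
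function inequalities, and showed that they can be obtained by extrapolation,
as is done here.

Section \ref{prelim} lists the classical linear facts that we use, and
Section \ref{maxsec} proves the maximal inequality. Theorem \ref{main} is
proved in Section \ref{mainsec}. Theorems \ref{pseudo} and \ref{mixed} are
deduced in Section \ref{pseudosec} and Appendix \ref{app}.

\section{Notations and preliminaries}\label{prelim}

Fix a smooth even function $\varphi$, nonincreasing on $[0,\infty)$, equal to
$1$ on $[-1,1]$ and supported in $[-2,2]$. Put $\varphi_k(t)=\varphi(2^{-k}t)$
and $\psi_k=\varphi_k-\varphi_{k-1}$. For $\Lambda\subseteq\{1,2\}$ and
$k\in\Z^\Lambda$, let $\Delta_k^\Lambda$ be the multiplier on $\R^2$ with
symbol $\prod_{i\in\Lambda}\psi_{k_i}(\xi_i)$; it is the identity if $\Lambda$
is empty. Inequalities between vectors are meant in each coordinate, and
$2^k\xi=(2^{k_1}\xi_1,2^{k_2}\xi_2)$.

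Let $M=M_1M_2$, where $M_i$ is the uncentered Hardy--Littlewood maximal
operator in $x_i$. The classes $A_p$ increase with $p$, and their union is
$A_\infty$. By H\"older's inequality, weighted geometric means of $A_\infty$
weights belong to $A_\infty$. We use four standard facts. The first three
follow by iterating their one-variable versions.

\begin{itemize}
\item[(FS)] (Fefferman--Stein inequality \cite{AJ,GR}.) For $1<p,q<\infty$ and
$w\in A_p$,
\[
\Big\|\Big(\sum_n(Mu_n)^q\Big)^{1/q}\Big\|_{L^p(w)}\lesssim
\Big\|\Big(\sum_n|u_n|^q\Big)^{1/q}\Big\|_{L^p(w)}.
\]
\item[(LP)] (Littlewood--Paley inequality \cite{Ku,RFS}.) For $1<p<\infty$,
$w\in A_p$ and $u\in L^p(w)$, we have
$\|(\sum_k|\Delta^\Lambda_ku|^2)^{1/2}\|_{L^p(w)}\sim\|u\|_{L^p(w)}$.
\item[(P)] (Peetre's inequality \cite[Section 1.3.1]{Tr}.) Let $t>0$ and
$u\in\mathcal S(\R^2)$, and suppose that $|\xi_i|\le2^{k_i+3}$ on $\supp\hat u$
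for $i\in\Lambda$. If $y_i=x_i$ for $i\notin\Lambda$, then
\[
|u(y)|^t\lesssim M(|u|^t)(x)\prod_{i\in\Lambda}(1+2^{k_i}|x_i-y_i|).
\]
\item[(E)] (Extrapolation \cite[Theorem 2.1]{CMP}, for the basis of
rectangles.) Let $0<r<\infty$. Suppose that the pairs $(U,V)$ in some family of
pairs of nonnegative functions satisfy
$\|U\|_{L^r(w)}\lesssim\|V\|_{L^r(w)}$ for every $w\in A_\infty$, with finite
left side. Then, for $0<q<\infty$, $w\in A_\infty$ and any pairs $(U_n,V_n)$ in
the family,
\[
\Big\|\Big(\sum_nU_n^q\Big)^{1/q}\Big\|_{L^r(w)}\lesssim
\Big\|\Big(\sum_nV_n^q\Big)^{1/q}\Big\|_{L^r(w)}.
\]
\end{itemize}

For $q\in[1,\infty]^2$ and a sequence $(u_k)_{k\in\Z^2}$, let $\|u\|_{\ell^q}$
be the larger of the two iterated norms with exponent $q_1$ in $k_1$ and $q_2$
in $k_2$. By Minkowski's inequality, this is the one with the larger exponent
inside. Applying H\"older's inequality in one index at a time gives
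\begin{equation}\label{holder}
\|uv\|_{\ell^q}\le\|u\|_{\ell^{q'}}\|v\|_{\ell^{q''}}
\qquad\text{if }\ \frac1{q_i}\le\frac1{q_i'}+\frac1{q_i''}\ \text{ for }i=1,2 .
\end{equation}
For a sequence of functions, $\|u\|_{L^r(w;\ell^q)}$ is the $L^r(w)$ norm of
$\|u(\cdot)\|_{\ell^q}$.

\begin{definition}
A finite family $(G_k)$ of Schwartz functions on $\R^2$ is lacunary in the
$i$-th variable if $2^{k_i-3}\le|\xi_i|\le2^{k_i+3}$ on $\supp\widehat{G_k}$
for every $k$. For $q\in\{1,2\}^2$, a finite family $(G_k)_{k\in\Z^2}$ has
type $q$ if it is lacunary in the $i$-th variable whenever $q_i=2$.
\end{definition}

\section{A maximal inequality}\label{maxsec}

\begin{lemma}\label{lem}
Let $\emptyset\ne\Lambda\subseteq\{1,2\}$, and let $(G_k)_{k\in\Z^\Lambda}$ be
lacunary in each variable $i\in\Lambda$. For $0<r<\infty$ and $w\in A_\infty$,
\[
\Big\|\sup_l\Big|\sum_{k\le l}G_k\Big|\Big\|_{L^r(w)}\lesssim
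\Big\|\Big(\sum_k|G_k|^2\Big)^{1/2}\Big\|_{L^r(w)}.
\]
\end{lemma}

\begin{proof}
All convolutions and averages are taken in the variables $x_i$, $i\in\Lambda$.
Fix $p>\max(1,r)$ with $w\in A_p$. Choose a smooth $\rho$ supported in
$[-1,1]$, with $\int\rho=0$ and $\hat\rho(t)\ne0$ for $1/8\le|t|\le8$; the
derivative of a narrow positive bump will do. Put
$\rho_k(x)=\prod_{i\in\Lambda}2^{k_i}\rho(2^{k_i}x_i)$.

\emph{Step 1: an $L^p$ bound.} For every finite family $(u_k)$ in $L^p(w)$,
\begin{equation}\label{step1}
\Big\|\sup_l\Big|\sum_{k\le l}\rho_k*u_k\Big|\Big\|_{L^p(w)}\lesssim
\Big\|\Big(\sum_k|u_k|^2\Big)^{1/2}\Big\|_{L^p(w)}.
\end{equation}
Indeed, write $\rho_k*u_k=\sum_{n\in\Z^\Lambda}v_{k,n}$ with
$v_{k,n}=\Delta^\Lambda_{k+n}(\rho_k*u_k)$. Since $\rho$ is smooth and has mean
zero, $|v_{k,n}|\lesssim2^{-|n|}Mu_k$. Fix $n$, restrict $k$ to one residue
class modulo $3$ in each coordinate, and let $V=\sum_kv_{k,n}$. The spectra of
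the terms are now separated. Hence every partial sum $\sum_{k\le l}v_{k,n}$ is
obtained from $V$ by a multiplier $\prod_{i\in\Lambda}\varphi_{l'_i}(\xi_i)$,
and is $O(MV)$. Also, each $\Delta^\Lambda_mV$ involves only one $k$, and each
$k$ occurs for boundedly many $m$. So (FS) and (LP) give
\[
\|MV\|_{L^p(w)}\lesssim
\Big\|\Big(\sum_k|v_{k,n}|^2\Big)^{1/2}\Big\|_{L^p(w)}\lesssim
2^{-|n|}\Big\|\Big(\sum_k|u_k|^2\Big)^{1/2}\Big\|_{L^p(w)}.
\]
Summing over the classes and over $n$ proves \eqref{step1}.

\emph{Step 2: a larger square function.} Dividing by $\widehat{\rho_k}$ on the
spectrum of $G_k$, we write $G_k=\rho_k*H_k$, where $H_k$ is the convolution of
$G_k$ with the $L^1$-normalized dilate of a fixed Schwartz function. Let
$I_k(x)$ be the set of $y$ with $|y_i-x_i|\le2^{-k_i}$ for $i\in\Lambda$ and
$y_i=x_i$ otherwise. Put
\[
H_k^*(x)=\sup_{I_k(x)}|H_k|,\qquad\sigma=\Big(\sum_k(H_k^*)^2\Big)^{1/2}.
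\]
By (P) with $t=r/p$, we have $H_k^*\lesssim M(|G_k|^t)^{1/t}$. Then (FS) with
exponents $p$ and $2/t$ gives
$\|\sigma\|_{L^r(w)}\lesssim\|(\sum_k|G_k|^2)^{1/2}\|_{L^r(w)}$.

\emph{Step 3: level sets.} Let $\lambda>0$ and $\Omega=\{\sigma>\lambda\}$.
Define $u_k(y)=H_k(y)$ if at most half of $I_k(y)$ lies in $\Omega$, and
$u_k(y)=0$ otherwise. Since $|H_k(y)|\le H_k^*$ on $I_k(y)$, we have
\begin{equation}\label{uk}
|u_k|\le2M(H_k^*\one_{\Omega^c}).
\end{equation}
If $M\one_\Omega(x)\le1/2$, then $u_k=H_k$ on $I_k(x)$, because $y\in I_k(x)$
implies $x\in I_k(y)$. At such points $G_k(x)=\rho_k*u_k(x)$ for all $k$. The
remaining points form a set of $w$-measure $O(w(\Omega))$, as $M$ is bounded on
$L^p(w)$. Therefore Chebyshev's inequality, \eqref{step1}, \eqref{uk} and (FS)
give
\[
w\Big\{\sup_l\Big|\sum_{k\le l}G_k\Big|>\lambda\Big\}\lesssim
w\{\sigma>\lambda\}+\lambda^{-p}\int_{\{\sigma\le\lambda\}}\sigma^pw .
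\]
Integrate against $\lambda^{r-1}d\lambda$. As $r<p$, the right side becomes a
multiple of $\int\sigma^rw$, and Step 2 finishes the proof.
\end{proof}

Given $A\subseteq\{1,2\}$, we take partial sums in the indices belonging to $A$
and freeze the others:
\[
G^A_j:=\sup_{l\in\Z^A}\Big|
\sum_{\substack{k_i\le l_i\ (i\in A)\\ k_i=j_i\ (i\notin A)}}G_k\Big|,
\qquad
q^A_i:=\begin{cases}\infty,&i\in A,\\ q_i,&i\notin A.\end{cases}
\]
Note that $G^A_j$ does not depend on $j_i$ for $i\in A$.

\begin{proposition}\label{max}
If $(G_k)_{k\in\Z^2}$ has type $q$, then for $A\subseteq\{1,2\}$, $0<r<\infty$
and $w\in A_\infty$,
\[
\|G^A\|_{L^r(w;\ell^{q^A})}\lesssim\|G\|_{L^r(w;\ell^q)}.
\]
In particular, $\|\sum_kG_k\|_{L^r(w)}\lesssim\|G\|_{L^r(w;\ell^q)}$.
\end{proposition}

\begin{proof}
There is nothing to prove if $A=\emptyset$. Let $A=\{1\}$; the case $A=\{2\}$
is symmetric. If $q_1=1$, use the triangle inequality. If $q_1=2$, apply Lemma
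\ref{lem} with $\Lambda=\{1\}$ for each $k_2$, and then (E) with exponent
$q_2$. Finally, let $A=\{1,2\}$. If $q=(2,2)$, this is Lemma \ref{lem}.
Otherwise we may assume $q_2=1$. Then $G^A\le\sum_{j_2}G^{\{1\}}_j$, and we are
back in the case $A=\{1\}$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{mainsec}

\subsection{Reduction of the symbols}

For nonzero real $\xi,\eta,\zeta$ we have
\[
1=\sum_{k\in\Z}\big[\psi_k(\eta)\varphi_{k-3}(\zeta)
+\varphi_{k-3}(\eta)\psi_k(\zeta)
+\psi_k(\eta)(\varphi_{k+2}-\varphi_{k-3})(\zeta)\big]
\]
and, for each $k$,
\[
1=\varphi_{k-4}(\xi)+(\varphi_{k+5}-\varphi_{k-4})(\xi)
+\sum_{j\ge k+6}\psi_j(\xi).
\]
Insert the second identity into the first, and do so in both parameters. This
splits $m_1m_2$ into finitely many symbols of the form
\begin{gather}
\sum_{(j,k)\in\mathcal J}m_1(\xi,\eta,\zeta)m_2(\eta,\zeta)\,
\Phi(2^{-j}\xi,2^{-k}\eta,2^{-k}\zeta),\label{piece}\\
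\Phi(\xi,\eta,\zeta)=\prod_{i=1}^2
\phi^f_i(\xi_i)\phi^g_i(\eta_i)\phi^h_i(\zeta_i).\notag
\end{gather}
For each $i$, the cutoffs are given by one row from each of the following
tables. The other columns define exponents for later use.
\[
\renewcommand{\arraystretch}{1.25}
\begin{array}{cc|ccc}
\phi^g_i&\phi^h_i&q^g_i&q^h_i&q_i\\ \hline
\psi_0&\varphi_{-3}&2&\infty&2\\
\varphi_{-3}&\psi_0&\infty&2&2\\
\psi_0&\varphi_2-\varphi_{-3}&2&2&1
\end{array}
\qquad\qquad
\begin{array}{c|ccc}
\phi^f_i&q^f_i&q^A_i&\tau_i\\ \hline
\varphi_{-4}&\infty&q_i&q_i\\
\varphi_5-\varphi_{-4}&2&q_i&1\\
\psi_0&2&\infty&2
\end{array}
\]
Here $A$ is the set of $i$ with $\phi^f_i=\psi_0$, and
\[
\mathcal J=\{(j,k)\in\Z^2\times\Z^2:\ k_i\le j_i-6\text{ for }i\in A,\quad
k_i=j_i\text{ for }i\notin A\}.
\]
In every row we have
\begin{equation}\label{rows}
\frac1{q_i}=\frac1{q^g_i}+\frac1{q^h_i},\qquad
\frac1{\tau_i}\le\frac1{q^f_i}+\frac1{q^A_i}.
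\end{equation}

Fix one symbol \eqref{piece}. By dominated convergence and Fatou's lemma, we
may restrict $j$ and $k$ to a large square in $\Z^2$, provided that our bounds
do not depend on the square.

Let $L=2^8$. Choose $\tilde\Phi\in C_c^\infty((-L/2,L/2)^6)$, equal to $1$ on
$\supp\Phi$, which vanishes near $\{\eta_i=\zeta_i=0\}$ for $i=1,2$ and near
$\{\xi_i=0\}$ for $i\in A$. For $\nu,\mu\in\Z^6$, let $c^\nu(j,k)$ and
$d^\mu(k)$ be the Fourier coefficients on $[-L/2,L/2]^6$ of
\[
\tilde\Phi(\xi,\eta,\zeta)\,m_1(2^j\xi,2^k\eta,2^k\zeta)
\qquad\text{and}\qquad
\tilde\Phi(\xi,\eta,\zeta)\,m_2(2^k\eta,2^k\zeta),
\]
respectively. For $i\in A$, we allow $k_i$ in $c^\nu(j,k)$ to be any real
number with $k_i\le j_i$. On $\supp\tilde\Phi$,
\[
|2^{j_i}\xi_i|+|2^{k_i}\eta_i|+|2^{k_i}\zeta_i|\sim2^{j_i},\qquad
|2^{k_i}\eta_i|+|2^{k_i}\zeta_i|\sim2^{k_i}.
\]
So by \eqref{BM}, all derivatives of the two rescaled symbols are bounded
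there, and each derivative of the rescaled $m_1$ in $\eta_i$ or $\zeta_i$ gains
a factor $2^{k_i-j_i}$. Moreover, $\partial_{k_i}$ acts on the rescaled $m_1$
as $(\log2)(\eta_i\partial_{\eta_i}+\zeta_i\partial_{\zeta_i})$. Integration by
parts now gives, for every $B\subseteq A$,
\begin{equation}\label{coef}
\Big|\Big(\prod_{i\in B}\partial_{k_i}\Big)c^\nu(j,k)\Big|\lesssim
(1+|\nu|)^{-50}\prod_{i\in B}2^{k_i-j_i},\qquad
|d^\mu(k)|\lesssim(1+|\mu|)^{-50}.
\end{equation}

After multiplying the two Fourier series, the operator with symbol
\eqref{piece} becomes $\sum_{\nu,\mu}T^{\nu,\mu}$, where
\[
T^{\nu,\mu}=\sum_jP_jf\cdot U_j,\qquad
U_j=\sum_{k:\,(j,k)\in\mathcal J}c^\nu(j,k)G_k,\qquad
G_k=d^\mu(k)\,Q_kg\,R_kh .
\]
Here $P_0$ has the symbol
$\phi^f_1(\xi_1)\phi^f_2(\xi_2)e^{2\pi in\cdot\xi/L}$, with $n$ the
$\xi$-component of $\nu+\mu$, and $P_j$ has this symbol evaluated at
$2^{-j}\xi$. The multipliers $Q_k$ and $R_k$ are formed in the same way from
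$\phi^g$ and $\phi^h$. All three are taken to be zero for indices outside the
chosen square.

\subsection{H\"older type estimates}

Fix $\nu,\mu$ and put $N=1+|\nu|+|\mu|$. We need three observations.

\smallskip
\emph{(a) Linear bounds.} For $1<p<\infty$ and $w\in A_p$,
\begin{equation}\label{lin}
\|(P_jf)_j\|_{L^p(w;\ell^{q^f})}\lesssim N^4\|f\|_{L^p(w)},
\end{equation}
and likewise for $Q_kg$ and $R_kh$, with exponents $q^g$ and $q^h$. Indeed, let
$\Lambda=\{i:q^f_i=2\}$. For $i\in\Lambda$, the cutoff $\phi^f_i$ is supported
in $2^{-6}\le|t|\le2^6$. The kernel of $P_0$ is a fixed Schwartz function
translated by $O(N)$, so it is $O(N^4\prod_i(1+|x_i|)^{-2})$. Hence
\[
|P_jf|\lesssim N^4\sum_{l\in\Z^\Lambda,\ |l_i-j_i|\le6}M\Delta^\Lambda_lf .
\]
The right side does not depend on $j_i$ for $i\notin\Lambda$, so \eqref{lin}
follows from (FS) and (LP).

\smallskip
\emph{(b) Supports.} The family $(G_k)$ has type $q$, and $(P_jf\cdot U_j)$ has
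type $\tau$. Indeed, on $\supp\widehat{G_k}$ we always have
$|\xi_i|\le2^{k_i+4}$, and $2^{k_i-2}\le|\xi_i|\le2^{k_i+2}$ if $q_i=2$. Now
suppose that $\tau_i=2$. If $i\notin A$, then $q_i=2$, $k_i=j_i$, and $P_jf$
has $i$-th frequency at most $2^{j_i-3}$ in size. If $i\in A$, then $U_j$ has
$i$-th frequency at most $2^{j_i-2}$ in size, while that of $P_jf$ is between
$2^{j_i-1}$ and $2^{j_i+1}$. In both cases the product is lacunary in the
$i$-th variable.

\smallskip
\emph{(c) Summation by parts.} For each $i\in A$, apply to $U_j$, in the index
$k_i$ and with $J=j_i-6$, the identity
\[
\sum_{k\le J}c(k)G_k=c(J)\sum_{k\le J}G_k
-\int_{-\infty}^Jc'(t)\sum_{k\le t}G_k\,dt .
\]
Every partial sum that appears is at most $G^A_j$ in absolute value. By
\eqref{coef}, the derivatives of $c^\nu$ that appear are integrable, uniformly
in $j$. Thus
\begin{equation}\label{abel}
|U_j|\lesssim(1+|\nu|)^{-50}\,G^A_j .
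\end{equation}

\smallskip
We now combine these facts. Let $w_1\in A_{p_1}$, $v\in A_\infty$,
$1/s=1/r-1/p_1$ and $w=w_1^{r/p_1}v^{r/s}$, so that $w\in A_\infty$. Then
\begin{align}
\|T^{\nu,\mu}\|_{L^r(w)}
&\lesssim\|(P_jf\cdot U_j)_j\|_{L^r(w;\ell^\tau)}\notag\\
&\lesssim(1+|\nu|)^{-50}\,\|(P_jf)_j\|_{L^{p_1}(w_1;\ell^{q^f})}\,
\|G^A\|_{L^s(v;\ell^{q^A})}\notag\\
&\lesssim(1+|\nu|)^{-50}N^4\,\|f\|_{L^{p_1}(w_1)}\,
\|G\|_{L^s(v;\ell^q)}\notag\\
&\lesssim N^{-46}\,\|f\|_{L^{p_1}(w_1)}\,
\Big\|\,\|(Q_kg)_k\|_{\ell^{q^g}}\|(R_kh)_k\|_{\ell^{q^h}}\Big\|_{L^s(v)}.
\label{chain}
\end{align}
The first line is Proposition \ref{max}, which applies by (b). The second uses
\eqref{abel}, then \eqref{holder} with \eqref{rows}, and then H\"older's
inequality in $x$. The third uses \eqref{lin} and Proposition \ref{max} again.
The fourth uses the bound for $d^\mu$ in \eqref{coef}, and \eqref{holder} with
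\eqref{rows}.

Take $v=w_2^{s/p_2}w_3^{s/p_3}$, which lies in $A_\infty$. Then $w$ is the
weight in the theorem, and H\"older's inequality and \eqref{lin} give
\[
\|T^{\nu,\mu}\|_{L^r(w)}\lesssim N^{-38}\,
\|f\|_{L^{p_1}(w_1)}\|g\|_{L^{p_2}(w_2)}\|h\|_{L^{p_3}(w_3)}.
\]
Since $r>1/3$, the series $\sum_{(\nu,\mu)\in\Z^{12}}N^{-38\min(r,1)}$
converges. We may therefore sum over $\nu$ and $\mu$, and Theorem \ref{main} is
proved.\qed

\section{Proof of Theorem \ref{pseudo}}\label{pseudosec}

As in \cite{DL,LPZ}, we reduce to an estimate on unit squares. For $n\in\Z^2$,
let $S_n=n+[0,1]^2$ and $\omega_n(y)=1+|y-n|^2$. Put $f_n=f/\omega_n$, and
define $g_n,h_n$ in the same way. We claim that, uniformly in $n$,
\begin{equation}\label{local}
\|T_{a,b}(f,g,h)\|_{L^r(S_n)}\lesssim
\|f_n\|_{L^{p_1}}\|g_n\|_{L^{p_2}}\|h_n\|_{L^{p_3}}.
\end{equation}

Suppose first that $a$ and $b$ do not depend on $x$. Since $f=\omega_nf_n$ and
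$\omega_n$ is a polynomial, integration by parts gives, for a smooth symbol $m$
with bounded derivatives,
\[
\int m(\xi)\hat f(\xi)e^{2\pi ix\cdot\xi}\,d\xi
=\int\Big[\omega_n\Big(x+\frac{\nabla_\xi}{2\pi i}\Big)m\Big](\xi)\,
\widehat{f_n}(\xi)e^{2\pi ix\cdot\xi}\,d\xi .
\]
Use this in each of $\xi,\eta,\zeta$. It shows that $T_{a,b}(f,g,h)(x)$ is a
finite linear combination, with coefficients independent of $n$, of terms
\[
(x-n)^\gamma\,T_{\partial^\alpha a,\,\partial^\beta b}(f_n,g_n,h_n)(x).
\]
By \eqref{BS}, $\partial^\alpha a\in\BM(\R^6)$ and
$\partial^\beta b\in\BM(\R^4)$. So Theorem \ref{main} gives \eqref{local}, with
a constant controlled by the product of a seminorm of $a$ and a seminorm of
$b$.

In general, multiply $a$ by $\chi(x-n)$, where $\chi\in C_c^\infty((-1,2)^2)$
equals $1$ on $[0,1]^2$, and expand in a Fourier series in $x$. For $x\in S_n$
we obtain
\[
a(x,\xi,\eta,\zeta)=\sum_{l\in\Z^2}e^{2\pi il\cdot x/3}a_{n,l}(\xi,\eta,\zeta),
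\]
where each seminorm \eqref{BS} of $a_{n,l}$ is $O((1+|l|)^{-10})$, uniformly in
$n$. Expand $b$ in the same way. Since $10\min(r,1)>2$, the estimates for the
individual terms can be summed, and \eqref{local} follows.

Finally, $\sum_n\omega_n(y)^{-p}\lesssim1$ for $p>1$. Thus
$\sum_n\|f_n\|_{L^{p_1}}^{p_1}\lesssim\|f\|_{L^{p_1}}^{p_1}$, and similarly for
$g$ and $h$. Summing the $r$-th powers of \eqref{local} over $n$, and using
H\"older's inequality with $r/p_1+r/p_2+r/p_3=1$, proves the theorem.\qed

\appendix
\section{Proof of Theorem \ref{mixed}}\label{app}

Apply \eqref{chain} with $w_1=w_{1,1}\otimes w_{1,2}$ and $v=v_1\otimes v_2$,
where $v_i=w_{2,i}^{s/p_{2,i}}w_{3,i}^{s/p_{3,i}}$. These weights lie in
$A_{p_1}$ and $A_\infty$, and $w_1^{r/p_1}v^{r/s}$ is the weight $w$ of the
theorem. The multipliers $Q_k=Q^1_{k_1}\otimes Q^2_{k_2}$ and
$R_k=R^1_{k_1}\otimes R^2_{k_2}$ are tensor products, as are $g$ and $h$. So
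the last norm in \eqref{chain} equals
\[
\prod_{i=1}^2\Big\|\,\|(Q^i_lg_i)_l\|_{\ell^{q^g_i}}
\|(R^i_lh_i)_l\|_{\ell^{q^h_i}}\Big\|_{L^s(v_i)}.
\]
We have $1/s=1/p_{2,i}+1/p_{3,i}$ for each $i$. By H\"older's inequality and
the one-variable version of \eqref{lin}, whose constant is $O(N^2)$, this
product is at most a constant times
\[
N^8\prod_{i=1}^2\|g_i\|_{L^{p_{2,i}}(w_{2,i})}\|h_i\|_{L^{p_{3,i}}(w_{3,i})}.
\]
The sum over $\nu$ and $\mu$ converges as before.\qed

\end{document}
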